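\documentclass[11pt,a4paper]{article}
\usepackage{times,amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{{\mathbf O}}
\newcommand{\Kr}{K_{\rm reg}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\qed}{\hfill$\square$}

\title{Existence of weak solutions beyond collision\\ for viscous fluid-solid systems with slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

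\begin{document}
\maketitle

\begin{abstract}
We consider finitely many smooth rigid bodies in a three-dimensional container filled with an incompressible Navier-Stokes fluid, with Navier slip conditions on all boundaries. Collisions do occur in this model, and the weak solutions of G\'erard-Varet and Hillairet stop at the first one. We construct weak solutions that go through every collision satisfying two explicit geometric conditions. For an open and dense set of shapes, these solutions are global for all data of finite energy, and they approach the set of equilibria with nonnegative contact reactions. We also show that some geometric condition is needed: a ball wedged in a suitable smooth container admits no weak solution. The main step is an estimate of the hydrodynamic force which is uniform in the distance between the solids.
\end{abstract}

\section{Introduction}

This paper is about solids that touch one another inside a viscous liquid. In sedimentation, for instance, grains hit the wall, then roll, slide or leave it, and finally come to rest. A model of such a process must have solutions after the first contact.

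\medskip
Let $\Omega\subset\R^3$ be a bounded container, and let $S_1(t),\dots,S_N(t)\subset\Omega$ be rigid bodies, with constant densities $\rho_i>0$ and rigid velocity fields $u_i$. We regard $S_0:=\R^3\setminus\overline\Omega$ as one more solid, with velocity $u_0=0$. The remaining region $F(t)$ is filled by a fluid of density $\rho_F>0$ and viscosity $\mu>0$:
\begin{equation}\label{NS}
\rho_F(\pa_tu_F+u_F\cdot\na u_F)=\dv\Sigma_F-\rho_Fg,\qquad \dv u_F=0\qquad\mbox{in }F(t).
\end{equation}
Here $\Sigma_F=2\mu D(u_F)-p_FI$, and the constant vector $-g$ is gravity. Let $\nu_i$ be the unit normal to $\pa S_i$ pointing out of $S_i$, and let $\cR$ be the space of rigid vector fields. In the absence of contact, Newton's laws read
\begin{equation}\label{newton}
\int_{S_i(t)}\rho_i(\pa_tu_i+u_i\cdot\na u_i+g)\cdot\xi=\int_{\pa S_i(t)}\Sigma_F\nu_i\cdot\xi,\qquad \xi\in\cR,\quad 1\le i\le N.
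\end{equation}
The system is closed by Navier conditions, with friction coefficients $\alpha_i>0$:
\begin{equation}\label{slip}
(u_F-u_i)\cdot\nu_i=0,\qquad (\Sigma_F\nu_i)\times\nu_i=\alpha_i(u_F-u_i)\times\nu_i\qquad\mbox{on }\pa S_i(t),\quad 0\le i\le N.
\end{equation}

\medskip
When \eqref{slip} is replaced by no-slip conditions, global weak solutions were obtained by San Mart\'in, Starovoitov and Tucsnak \cite{SST} in dimension two, and by Feireisl \cite{Fe} in dimension three. In the latter case a solution can be continued by letting the solids stick together; see \cite{BN} for a recent use of this rule, and \cite{BFRZ} for the large time behaviour without external forces. However, no-slip conditions prevent a falling ball from reaching a flat wall \cite{Hi,HT}.

\medskip
This paradox is a reason to study \eqref{slip}. For one body and $C^{1,1}$ boundaries, G\'erard-Varet and Hillairet \cite{GH} proved that weak solutions of \eqref{NS}--\eqref{slip} exist \emph{up to the first collision}. With Wang \cite{GHW}, they then showed that a falling ball does reach the wall in finite time, so that this restriction is effective. The existence theorems for compressible fluids \cite{NRRS} and for viscoelastic solids \cite{CKS} also stop at collision. Two results go further, for different problems. Neustupa and Penel \cite{NP} solve the fluid equations around colliding bodies whose motion is prescribed. Chemetov and Ne\v casov\'a \cite{CN} obtain global solutions with slip on the body and no slip on the container; in this mixed case the falling ball again fails to touch the wall \cite{GHW}. To our knowledge, existence after collision for the coupled system \eqref{NS}--\eqref{slip} has remained open, even for one ball in a spherical container.

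\medskip
\emph{We prove that global weak solutions exist for generic smooth shapes, for any number of bodies, and for all data of finite energy.} The solids may touch initially, and they are not frozen at contact. Our solutions obey Archimedes' principle in large time: for instance, a light ball lying at the bottom of a spherical container ends up at the top. \emph{We also prove that this existence statement is false for some smooth shapes.}

\medskip
Section \ref{results} gives the definitions, the theorems and an outline of the argument. The proofs are divided as follows.
\begin{itemize}
\item Section \ref{film} treats an auxiliary two-dimensional problem, which describes the fluid film between two solids. A model case is solved in the appendix.
\item Section \ref{approx} derives from it a lifting of normal velocities, and builds approximate solutions.
\item Section \ref{convergence} carries out the passage to the limit and the large time analysis.
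\item Section \ref{geometry} contains the genericity argument and the counterexample.
\end{itemize}

\section{Main results and ideas}\label{results}

\subsection{Weak solutions in the presence of contact}

We fix bounded $C^\infty$ domains $\Omega,B_1,\dots,B_N$, called the \emph{shapes}, and set $B_0:=S_0$. A configuration is an $N$-tuple of rigid motions $q=(q_1,\dots,q_N)\in{\cal G}:=SE(3)^N$. We put $q_0:={\rm Id}$ and
$$S_i(q):=q_i(B_i),\qquad F(q):=\R^3\setminus\bigcup_{i=0}^N\overline{S_i(q)}.$$
Let $K$ be the compact set of configurations for which the open sets $S_0,\dots,S_N$ are pairwise disjoint. A \emph{contact} of $q\in K$ is a triple $(i,j,x)$ with $i\ne j$ and $x\in\pa S_i\cap\pa S_j$. At such a point $\nu_i=-\nu_j$, and no third solid is present. The set of $q\in K$ without contact is denoted $K_+$; it is open in ${\cal G}$.

We identify $\xi=(\xi_1,\dots,\xi_N)\in\cR^N$ with the tangent vector $(\xi_i\circ q_i)_i$ to ${\cal G}$, we write $\pa_\xi$ for the derivative with respect to $q$ in this direction, and we always set $\xi_0:=0$.

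\medskip
A velocity at $q$ is a pair $u=(u_F,u_S)$, with $u_F\in L^2(F(q))$ and $u_S=(u_1,\dots,u_N)\in\cR^N$. We identify it with the field on $\R^3$ equal to $u_F$ in $F$ and to $u_i$ in $S_i$. Let $\cH_q$ be the space of velocities which are divergence free in $\R^3$. This constraint contains the first condition in \eqref{slip}. We set
\begin{align*}
(u,\varphi)_q&:=\rho_F\int_Fu_F\cdot\varphi_F+\sum_{i=1}^N\rho_i\int_{S_i}u_i\cdot\varphi_i,\qquad
\cV(q):=\sum_{i=1}^N(\rho_i-\rho_F)\int_{S_i}g\cdot x,\\
a_q(u,\varphi)&:=2\mu\int_FD(u_F):D(\varphi_F)+\sum_{i=0}^N\alpha_i\int_{\pa S_i}(u_F-u_i)\cdot(\varphi_F-\varphi_i).
\end{align*}
Contact points are removed from the surface integrals, so that the traces of $u_F\in H^1(F)$ make sense. The function $\cV$ is the potential energy of weight and buoyancy. Indeed $(g,\varphi)_q=\pa_{\varphi_S}\cV$ for $\varphi\in\cH_q$, because such a field has zero integral.

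\medskip
Let $\cX$ be the space of pairs $\varphi=(\varphi_F,\varphi_S)$, where $\varphi_F\in C^\infty(\R^3)$ is divergence free and $\varphi_S\in\cR^N$. The \emph{normal jump} of $\varphi$ is the following family of functions on the fixed surfaces $\pa B_i$:
$$f_q[\varphi]:=\Big(\big((\varphi_i-\varphi_F)\cdot\nu_i\big)\circ q_i\Big)_{0\le i\le N}.$$
These functions have zero mean on each connected component. The $C^\ell$ norm of such a family is denoted $\|\cdot\|_\ell$. Let $\cX_T$ be the space of compactly supported maps $[0,T)\to\cX$ that are Lipschitz in time with values in $C^k_{loc}(\R^3)\times\cR^N$, for every $k$. Given a motion $(q,u)$ with initial data $(q^0,u^0)$, we define for $\varphi\in\cX_T$
$$\cM(\varphi):=\int_0^T\Big(-(u,\pa_t\varphi)_q-\rho_F\int_Fu_F\otimes u_F:\na\varphi_F+a_q(u,\varphi)+\pa_{\varphi_S}\cV(q)\Big)dt-(u^0,\varphi(0))_{q^0}.$$

\begin{definition}\label{def}
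Let $q^0\in K$, $u^0\in\cH_{q^0}$ and $T\in(0,\infty]$. A weak solution of \eqref{NS}--\eqref{slip} on $[0,T)$ consists of a Lipschitz path $q:[0,T)\to K$ with $q(0)=q^0$, and of $u\in L^\infty(0,T;L^2(\R^3))$, such that:
\begin{itemize}
\item $u(t)\in\cH_{q(t)}$ and $\dot q(t)=u_S(t)$ for a.e. $t$, and $\int_0^T\|\na u_F\|^2_{L^2(F(q(t)))}dt<\infty$;
\item for a.e. $t\in(0,T)$,
\begin{equation}\label{energy}
\frac12(u(t),u(t))_{q(t)}+\cV(q(t))+\int_0^ta_q(u,u)\le\frac12(u^0,u^0)_{q^0}+\cV(q^0);
\end{equation}
\item $\cM(\varphi)=0$ for all $\varphi\in\cX_T$ such that $f_{q(t)}[\varphi(t)]=0$ for all $t$.
\end{itemize}
\end{definition}

Two comments are in order.
\begin{enumerate}
\item This is the formulation of \cite{GH}, written for $N$ bodies, with two changes. The test functions need only be Lipschitz in time, which enlarges their class. Also, we do not ask that $u_F$ extend to an element of $L^2(0,T;H^1(\Omega))$, since $F$ has cusps at contact. Such an extension exists on every compact time interval without contact.
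\item The test functions need not vanish near the contact points. When the contacts are nondegenerate, every rigid velocity with zero normal relative velocity at the contacts is the solid part of some $\varphi\in\cX$ with $f_q[\varphi]=0$ (Lemma \ref{rich}). Sliding, rolling and spinning are therefore tested.
\end{enumerate}

\subsection{Main results}

\begin{definition}
A configuration $q\in K$ is regular if it satisfies the following conditions.
\begin{description}
\item[(H1)] At each contact $(i,j,x)$, the two surfaces do not osculate, and they touch to finite order. That is, as $y\to x$ in $\pa S_i$, the function $\dist(y,S_j)$ is not $o(|y-x|^2)$, and it is bounded below by some power of $|y-x|$.
\item[(H2)] The solids are not wedged: there is $\zeta\in\cR^N$ such that $(\zeta_i-\zeta_j)(x)\cdot\nu_j(x)>0$ at each contact $(i,j,x)$.
\end{description}
The set of regular configurations is denoted $\Kr$.
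\end{definition}
Of course $K_+\subset\Kr$. Condition (H1) allows degenerate gaps such as $y_1^2+y_2^4$. Condition (H2) is the constraint qualification of Mangasarian and Fromovitz \cite{MF} for the non-overlapping constraint.

\begin{theorem}{\bf (Existence through regular collisions)}\label{thm1}

\noindent
For arbitrary smooth shapes, $q^0\in\Kr$ and $u^0\in\cH_{q^0}$, there are $T\in(0,\infty]$ and a weak solution on $[0,T)$ such that
$$\mbox{either}\quad T=\infty,\qquad\mbox{or}\quad\lim_{t\to T^-}q(t)\notin\Kr.$$
Moreover, there is an integer $\ell$ such that, for all $T'<T$ and all $\varphi\in\cX_T$ supported in $[0,T']$,
\begin{equation}\label{stress}
|\cM(\varphi)|\le C_{T'}\int_0^{T'}\Big\|\frac d{dt}f_{q(t)}[\varphi(t)]\Big\|_\ell\,dt.
\end{equation}
\end{theorem}
No compatibility is required of $\varphi$ in \eqref{stress}. By the Hahn-Banach theorem, this estimate says that the normal stresses on the solids exist as distributions, collisions included.

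\medskip
We endow shapes with the $C^\infty$ topology: two domains are close if the boundary of one is the normal graph of a $C^\infty$-small function over the boundary of the other.

\begin{theorem}{\bf (Global existence for generic shapes)}\label{thm2}

\noindent
i) The shapes $(\Omega,B_1,\dots,B_N)$ for which $\Kr=K$ form an open and dense set.

\noindent
ii) For these shapes and all $q^0\in K$, $u^0\in\cH_{q^0}$, there is a weak solution on $[0,\infty)$ with the following property. At every accumulation point $q^\infty$ of $q(t)$ as $t\to\infty$, there are numbers $\lambda_{ijx}\ge0$, indexed by the contacts of $q^\infty$, such that
\begin{equation}\label{equilibrium}
\pa_\xi\cV(q^\infty)=\sum_{(i,j,x)}\lambda_{ijx}\,(\xi_i-\xi_j)(x)\cdot\nu_j(x)\qquad\mbox{for all }\xi\in\cR^N.
\end{equation}
\end{theorem}
The proof also gives $\Kr=K$ for $N$ balls in a spherical container, for almost every choice of the radii. For one ball in a larger sphere this always holds, as there is at most one contact point.

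Relation \eqref{equilibrium} means that weight and buoyancy are balanced by normal reactions that push and never pull. It is not a consequence of Definition \ref{def}. Take $g\ne0$ and one ball, lighter than the fluid, at rest at the bottom of a spherical container. Staying there forever is a weak solution. But \eqref{equilibrium} only holds at the top, so in our solution the ball detaches and its center converges to the highest position.

\begin{theorem}{\bf (Non-existence at a wedge)}\label{thm3}

\noindent
There are a smooth container, a ball, and a configuration $q^0\in\overline{K_+}$ satisfying (H1), such that, for $g=e_3$, $\rho_1>\rho_F$ and $u^0=0$, no weak solution exists on any interval $[0,T)$. This remains true if only test functions that are $C^\infty$ in time are used.
\end{theorem}

Let us also say what is not proved. Our boundaries are smooth, whereas $C^{1,1}$ is enough before collision \cite{GH}. We do not select a rebound law, and the sign of the contact forces is only asserted for the limit states. The example of Theorem \ref{thm3} starts in contact: for exceptional shapes, we do not know whether all data without contact have a global solution. Nor do we know whether (H1) can be removed.

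\subsection{Strategy of proof}

We add a repulsive force of range $1/n$, which prevents contact, and let $n\to\infty$. The difficulty is that a test function for the limit motion has a small but nonzero normal jump $f$ for the approximate motions. This jump has to be removed by a solenoidal field $w$ in a gap whose width $h$ may be much smaller than $f$. The dissipation of $w$ is of order $\int f^2/h$, which is not bounded. The energy estimate alone thus gives no control of $a_q(u,w)$.

We shall choose $w$ so that \emph{the unbounded part of $a_q(u,w)$ is the time derivative of a bounded function of the configuration.} Here is the heuristic reason. The tangential velocity $U$ in the gap satisfies $\pa_th+\dv(hU)\approx0$. If the viscous and friction forces of $w$ balance a pressure $P\approx1/h$, then
$$a_q(u,w)\approx-\int hU\cdot\na P\approx-\int P\,\pa_th\approx-\frac d{dt}\int\ln h,$$
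and $\ln h$ remains integrable at contact. Three comments complete this outline.
\begin{enumerate}
\item The leading part of $w$ is a multiple of $\na\ln h$. It leaves a residual force which, for an anisotropic gap, is neither a pressure force nor square integrable. We cancel it near each nondegenerate local minimum of $h$. The estimates must be uniform when these minima merge or degenerate.
\item Together with (H2), the estimate on $a_q(u,w)$ bounds the total impulse of the repulsive forces. This gives compactness in time.
\item The lifting $f\mapsto w$ also provides Galerkin spaces that satisfy the constraints exactly, so that one passage to the limit is enough.
\end{enumerate}
Testing the equations with an explicit gap flow and its pressure is the method of \cite{Hi,HT,GHW}, where it serves to decide whether collision occurs in symmetric settings. The multiplier $\na\ln h$ is familiar from the entropy of Bresch and Desjardins \cite{BD}; see also the distance estimates of \cite{GrH}. Bounded deformation estimates were used for slip problems in \cite{CN}.

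\section{A lubrication problem}\label{film}

In this section we fix $q^*\in\Kr$ and an index $i$. We work in the frame of $S_i$, so that $\Gamma:=\pa S_i$ is a fixed surface, with normal $\nu$. The operators $\na$, $\na^2$, $\dv$, $\Delta$, the scalar $\curl$ and $\na^\perp:=\nu\times\na$ are those of $\Gamma$. The configuration $q\in K$ stays in a small neighbourhood of $q^*$, and \emph{all constants are uniform in $q$}. A dot denotes $\pa_\xi$ at a fixed point of $\Gamma$.

\subsection{Geometry of the gap}\label{gap}

By (H1), $q^*$ has finitely many contacts. To lighten notation, we assume that exactly one contact point $y^*$, with the solid $S_j$, lies on $\Gamma$. If there are several, the local constructions below are made near each of them. If there is none, they are omitted.

In the normal coordinates $(y,z)\mapsto y+z\nu(y)$, the solid $S_j(q)$ is given near $y^*$ by $z>h(q,y)$, with $h$ smooth and nonnegative. By (H1), $\na^2h(q^*,y^*)$ is nonnegative and nonzero. The Morse lemma with parameters provides coordinates $(x_1,x_2)$ on a square around $y^*$, depending smoothly on $q$, in which
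\begin{equation}\label{normalform}
h=x_1^2+\gamma(q,x_2),\qquad\gamma\ge0.
\end{equation}
By (H1) again, $\gamma(q^*,\cdot)$ vanishes to a finite order $k\ge2$ at $0$. After shrinking the square,
\begin{equation}\label{finitetype}
\gamma^{(k)}\ge C^{-1},\qquad\Delta h\ge C^{-1},\qquad h\le1,\qquad|\na h|\le C\sqrt h.
\end{equation}
The last bound is Glaeser's inequality for nonnegative $C^2$ functions. Note that \eqref{normalform}--\eqref{finitetype} imply (H1) for nearby configurations. Condition (H2) is open too, so \emph{$\Kr$ is relatively open in $K$.}

We fix a small neighbourhood $\omega$ of $y^*$, relatively compact in the square, and a cutoff $\vartheta\in C_c^\infty(\omega)$ equal to $1$ near $y^*$. Then $h\ge C^{-1}$ on $\omega\cap\{\vartheta\ne1\}$. We introduce the vector field
$$Z:=(\Delta h)\na h-\na^2h\,\na h.$$

\begin{lemma}\label{integrals}
One has $\int_\omega h^{-1/2}\le C$. Moreover, for each $C_1>0$ there is $C$ such that, for $q\in K_+$,
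$$\int_{\omega\cap\{\gamma''\le C_1h^{1/8}\}}\frac{|Z|^2}{h^2}\le C.$$
\end{lemma}
\emph{Proof.} Integration of $h^{-1/2}$ in $x_1$ gives at most $C(1+|\ln\gamma|)$. The first bound then follows from the classical sublevel estimate $|\{\gamma\le s\}|\le Cs^{1/k}$, valid when $\gamma^{(k)}\ge C^{-1}$.

For the second one, Taylor's formula gives $0\le\gamma\pm s\gamma'+\frac12s^2\gamma''+Cs^3$ for $s\in[0,1]$. We take $s=\gamma^{1/3}$, and then $s=\gamma^{1/2}h^{-1/16}$. On the set of integration, this yields
$$|\gamma''|\le Ch^{1/8},\qquad|\gamma'|\le C\gamma^{1/2}h^{1/16}.$$
In coordinates, $Z$ is the cofactor matrix of the covariant Hessian applied to $(\pa_1h,\pa_2h)$, divided by the determinant of the metric. The Christoffel symbols contribute $O(|\na h|^2)$. Hence $|Z|\le C(|\gamma'|+|x_1\gamma''|+h)$. With $\eps=1/16$, we get on the same set
$$|Z|^2h^{-2}\le C\big(1+|\gamma'|h^{\eps-3/2}+|\gamma''|h^{\eps-1}\big).$$
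The integral of the right-hand side in $x_1$ is at most $C(1+|\gamma'|\gamma^{\eps-1}+|\gamma''|\gamma^{\eps-1/2})$. By Rolle's theorem, the range of $x_2$ splits into at most $2k$ intervals on which $\gamma'$ and $\gamma''$ have constant signs. On each of them $\int|\gamma'|\gamma^{\eps-1}\le C$. Integrating by parts and using $|\gamma'|\le C\sqrt\gamma$, we also find
$$\int|\gamma''|\gamma^{\eps-1/2}\le C+\int\gamma'^2\gamma^{\eps-3/2}\le C+C\int|\gamma'|\gamma^{\eps-1}\le C.$$
This proves the lemma.\qed

\subsection{Flux and pressure}

Let $\alpha:=\alpha_i+\alpha_j$. As will appear in Section \ref{approx}, the viscous and friction forces in the film are described by the operator
$$L_hv:=-\mu\na^\perp(h\curl v)+(\alpha+2\mu\na^2h)v.$$
For a positive function $H$, we write $Y=\OO(H^s)$ when $|\na^lY|\le C_lH^{s-l/2}$ for $l=0,1,\dots$ Only a fixed finite number of these derivatives will be used. Accordingly, we fix once and for all a large integer $\ell$, so that $\|f\|_\ell$ controls all the derivatives of the data $f$ that occur. By Glaeser's inequality, $h=\OO(h)$. More generally, if $|Y|\le Ch$ on the square and $Y$ has bounded derivatives, then $Y=\OO(h)$ on $\omega$: apply Glaeser's inequality to $Ch+Y$.

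The following model case is proved in the appendix.

\begin{lemma}{\bf (Quadratic gaps)}\label{model}

\noindent
Let $A$ be a positive definite symmetric $2\times2$ matrix, with trace in a fixed compact subset of $(0,\infty)$. Set $\sigma:=\det A$ and $Q(X):=\frac12X\cdot AX$. There are functions $\Psi_A$ and $\Pi_A$ on $\R^2\setminus\{0\}$, smooth in $(A,X)$, such that
\begin{equation}\label{modeleq}
L_Q\big(Q^{-1}\na^\perp\Psi_A\big)+Q\na\Pi_A=\sigma X/Q
\end{equation}
for the Euclidean metric, and, uniformly in $A$,
$$\Psi_A=\sigma^{1/4}\OO(Q),\quad\Pi_A=\sigma^{1/4}\OO(Q^{-1}),\quad\pa_A\Psi_A=\sigma^{-2}\OO(Q),\quad\pa_A\Pi_A=\sigma^{-2}\OO(Q^{-1}).$$
\end{lemma}
Observe that $Z=\sigma X$ when $h-Q$ is constant. We can now state the main result of the section.

\begin{proposition}\label{propfilm}
To each smooth $f$ with zero mean on the components of $\Gamma$, one can associate linearly a tangent field $J$ on $\Gamma$, a function $P$ with compact support in $\omega$, and a number $G$, with the following properties.

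They are smooth in $(q,y)$ for $q\in K_+$. For $q\in K$, $G$ is continuous in $q$, and $J$, $\na J$ are continuous in $(q,y)$ away from contact points. Outside $\{\vartheta=1\}$, $J$ is uniformly smooth in $(q,y)$. Finally, if $q\in K_+$, $\|f\|_\ell\le1$ and $v:=J/h$, then $\dv J=f$ and
\begin{align}
&v=\OO(h^{-1/2}),\quad P=\OO(h^{-1})\quad\mbox{on }\omega,\qquad|G|\le C,\label{Fa}\\
&\|L_hv+h\na P\|_{L^2(\omega)}\le C,\label{Fb}\\
&\big\|h|\dot v|+h^{3/2}|\na\dot v|\big\|_{L^2(\omega)}\le C\big(|\xi|+\|h^{-1/2}\dot h\|_{L^2(\omega)}\big),\label{Fc}\\
&\Big|\int_\omega P\dot h+\dot G\Big|\le C|\xi|.\label{Fd}
\end{align}
\end{proposition}

\noindent\emph{Proof. Step 1: the leading part.} Set $\psi:=f/\Delta h$ on the square. Denoting by $\varsigma$ the density of the area element in the coordinates \eqref{normalform}, we define
$$J_1:=-\Big(\varsigma^{-1}\int_0^{x_1}\varsigma\,\na\psi\cdot\na h\,dx_1'\Big)\frac\pa{\pa x_1}.$$
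Then $\dv(\psi\na h+J_1)=f$. Also $|J_1|\le C|x_1|\sqrt h\le Ch$, so that $J_1=\OO(h)$. On the square, the field $\psi\na h+J_1-\na\Delta^{-1}f$ is solenoidal, hence equal to $\na^\perp\Theta$ with $\Theta(y^*)=0$. We multiply $\Theta$ by a cutoff equal to $1$ on $\omega$, and add its orthogonal gradient to $\na\Delta^{-1}f$. This gives a field $J_0$ on $\Gamma$, uniformly smooth in $(q,y)$, with $\dv J_0=f$ and
$$v_0:=J_0/h=\psi\na\ln h+\OO(h^0)\quad\mbox{on }\omega.$$
In particular $\curl v_0=\OO(h^{-1/2})$, so that $\na^\perp(h\curl v_0)$ is bounded. We set
$$p_0:=\vartheta\psi\,(\alpha+2\mu\Delta h),\qquad P_0:=p_0/h,\qquad G_0:=-\int_\omega p_0\ln h.$$
By the definition of $Z$,
\begin{equation}\label{residual}
L_hv_0+h\na P_0=-2\mu\psi Z/h+O(1).
\end{equation}
By Lemma \ref{integrals}, $\ln h$ is bounded in $L^2(\omega)$. Hence $G_0$ is bounded and continuous, and direct differentiation shows that $(v_0,P_0,G_0)$ satisfies \eqref{Fa}, \eqref{Fc} and \eqref{Fd}. It remains to cancel the term in $Z$.

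\medskip
\noindent\emph{Step 2: the correctors.} The function $h$ has at most $k-1$ critical points in the square, and they tend to $y^*$ as $q\to q^*$. Let $m$ be a nondegenerate local minimum. We use a fixed oriented chart $y$, with metric matrix ${\sf g}$, and set $X:={\sf g}(m)^{1/2}(y-m)$. Let $A$ be the Hessian of $h$ at $m$ in the variable $X$. Its trace is $\Delta h(m)$, so Lemma \ref{model} applies. With $\sigma$ and $Q$ as in that lemma, and a small constant $\kappa>0$, we put
$$c:=h(m),\qquad H:=c+Q(X),\qquad\tau:=\kappa\sigma^8,\qquad D_m:=\{H\le2\tau\}.$$
The eigenvalues of $A$ are comparable to $1$ and $\sigma$. We shall use repeatedly that
\begin{equation}\label{ellipse}
|X|\le C(H/\sigma)^{1/2},\qquad\int_{\R^2}b(H)\,dX=2\pi\sigma^{-1/2}\int_c^\infty b(s)\,ds\quad(b\ge0),\qquad|D_m|\le C\sigma^{15/2}.
\end{equation}
On $D_m$, Taylor's formula gives
\begin{equation}\label{taylor}
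h-H=\sigma^{-3/2}\OO(H^{3/2}).
\end{equation}
Similarly, $\psi$ and the metric differ from their values at $m$ by $\sigma^{-1/2}\OO(H^{1/2})$. For $\kappa$ small, it follows that $H/2\le h\le2H$ on $D_m$, and that $D_m\subset\{\vartheta=1\}$. Moreover, \emph{the sets $D_m$ are pairwise disjoint.} Indeed, in the chart, $h$ is strictly convex on a disc of center $m$ and radius $\sigma/C$, while $D_m$ lies in the disc of half this radius. If two such sets met, the larger disc would contain two critical points.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The cutoff
$$\theta:=\chi(H/\tau)\big(1-\chi(3Q/H)\big)$$
is $\OO(H^0)$. It is supported in $D_m\cap\{Q\ge H/3\}$, and equals $1$ when $3c\le H\le\tau$. We define
$$\Psi_m:=2\mu\psi(m)\,\theta\,\Psi_A,\qquad v_m:=h^{-1}\na^\perp\Psi_m,\qquad P_m:=2\mu\psi(m)\,\theta\,\Pi_A,$$
$$I(c,A):=\int_{\R^2}\theta\,\Pi_A\,dX,\qquad G_m:=2\mu\psi(m)\int_c^\infty I(s,A)\,ds,$$
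and finally
$$J:=J_0+\sum_m\na^\perp\Psi_m,\qquad P:=P_0+\sum_mP_m,\qquad G:=G_0+\sum_mG_m.$$
Since $|\pa_A\theta|\le C/\sigma$, Lemma \ref{model} and \eqref{ellipse} yield $|I|+|\pa_AI|\le C\sigma^{-5/2}\ln_+(2\tau/c)$. Hence
\begin{equation}\label{boundI}
\int_0^\infty\big(|I|+|\pa_AI|\big)(s,A)\,ds\le C\sigma^{11/2}.
\end{equation}
Property \eqref{Fa} and the relation $\dv J=f$ follow.

Nondegenerate minima depend smoothly on $q$, and they can only appear or disappear through $\sigma\to0$. Now the terms attached to $m$ vanish unless $\min h\le2\kappa\sigma^8$, the function $\Psi_m$ is supported in $\{h\le4\kappa\sigma^8\}$, and $|G_m|\le C\sigma^{11/2}$. This proves the assertions of smoothness and continuity. From now on, $q\in K_+$.

\medskip
\noindent\emph{Step 3: proof of \eqref{Fb}.} Consider on $D_m$ the expression
$$L_hv_m+h\na P_m-2\mu\psi Z/h.$$
Each of its terms is $\OO(H^{-1/2})$. Let us replace $h$ by $H$, $\psi$ by $\psi(m)$, and the metric by the Euclidean metric in $X$. By \eqref{taylor} and the line after it, the error is $O(\sigma^{-3/2})$. It is bounded in $L^2(D_m)$, by \eqref{ellipse}. The new expression is $2\mu\psi(m)$ times
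$$L_H\big(H^{-1}\na^\perp(\theta\Psi_A)\big)+H\na(\theta\Pi_A)-\sigma X/H.$$
Here each term is $O(\sigma^{1/4}H^{-1/2})$. Where $3c<H<\tau$, we have $\theta=1$. There, replacing $H$ by $Q$ costs $O(\sigma^{1/4}cH^{-3/2})$, and the result is zero by \eqref{modeleq}. The last display is therefore bounded on the whole of $D_m$ by
$$C\sigma^{1/4}H^{-1/2}\big(c/H+1_{\{H\ge\tau\}}\big).$$
By \eqref{ellipse}, the square of its $L^2$ norm is at most $C\int_c^\infty c^2s^{-3}ds+C\int_\tau^{2\tau}s^{-1}ds\le C$.

In view of \eqref{residual} and Lemma \ref{integrals}, it only remains to check the following claim: \emph{for $C_1$ large, every $y\in\omega$ at which $\lambda:=\gamma''>C_1h^{1/8}$ belongs to some $D_m$.} At such a point, $|\gamma'|\le C\sqrt h\le C(\lambda/C_1)^4$. As $\gamma'''$ is bounded, $\gamma'$ has a zero within distance $C\sqrt h/\lambda$, at which $\gamma''\in[\lambda/2,2\lambda]$. This provides a nondegenerate minimum $m$, with $\sigma$ comparable to $\lambda$ and $|y-m|\le C\sqrt h/\lambda$. At the point $y$, we get $|h-H|\le Ch^{3/2}\lambda^{-3}\le h$. Thus $H\le2(\lambda/C_1)^8\le\tau$, as claimed.

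\medskip
\noindent\emph{Step 4: derivatives with respect to $q$.} Differentiating the relation $\na h(q,m)=0$, we obtain
$$|\dot m|+|\dot A|+|\dot X|+|\pa_\xi(\psi(m))|\le C|\xi|/\sigma,\qquad\dot c=\dot h(m)=\dot h(y)+O(|\xi||X|).$$
By the chain rule and Lemma \ref{model},
$$\dot\Psi_m=\dot c\,\OO(H^0)+\sigma^{-3}|\xi|\,\OO(H^{1/2}).$$
Hence, on $D_m$,
$$h|\dot v_m|+h^{3/2}|\na\dot v_m|\le C\big(h^{-1/2}|\dot h|+\sigma^{-3}|\xi|\big).$$
As $\sigma^{-6}|D_m|\le C$, this gives \eqref{Fc}. Finally, $\int_{D_m}|X|/H\le C\sigma^{-1}\tau^{1/2}\le C$, so that
$$\int_\omega P_m\dot h=2\mu\psi(m)\,I(c,A)\,\dot c+O(|\xi|).$$
By \eqref{boundI}, the right-hand side equals $-\dot G_m+O(|\xi|)$. This is \eqref{Fd}.\qed

\section{Approximation}\label{approx}

\subsection{Inequalities that do not depend on the distance}

We write $\cN(u):=a_q(u,u)^{1/2}$. A velocity $u\in\cH_q$ is called smooth if $u_F\in C^\infty(\overline F)$.

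\begin{lemma}\label{korn}
There is $C$ such that, for all $q\in K_+$ and all smooth $u\in\cH_q$,
$$|u_S|+\|u_F\|_{L^2(\pa F)}+\|\na u_F\|_{L^2(F)}+\|u\|_{L^3(\R^3)}+\|u\|_{BV(\R^3)}\le C\cN(u).$$
\end{lemma}
\emph{Proof.} The symmetric gradient of $u$ in $\R^3$ is a measure, made of $D(u_F)$ and of the jumps at the interfaces. Its mass is at most $C\cN(u)$. Since $u=0$ outside $\Omega$, integration of its diagonal entries along the coordinate lines gives $\|u\|_{L^1}\le C\cN(u)$. This bounds $u_S$. The friction terms then bound the trace of $u_F$.

Next, for smooth solenoidal fields $v,w$ on $\overline F$, one has the classical identity
\begin{equation}\label{byparts}
\int_F\na v:(\na w)^T=\sum_{k=0}^N\int_{\pa S_k}\Big(v_\tau\cdot(\na\nu_k)w_\tau-v_\tau\cdot\na_\tau w_\nu-w_\tau\cdot\na_\tau v_\nu+(\dv_\tau\nu_k)v_\nu w_\nu\Big).
\end{equation}
The subscripts denote tangential and normal parts. To check it, write the left-hand side as $-\sum_k\int_{\pa S_k}\nu_k\cdot(v\cdot\na w)$, use $\nu_k\cdot\pa_\nu w=-\dv_\tau w$, and integrate by parts on $\pa S_k$. For $v=w=u_F$ we have $v_\nu=u_k\cdot\nu_k$, so the right-hand side is $O(\cN(u)^2)$. As $|\na v|^2=2|D(v)|^2-\na v:(\na v)^T$, the gradient is bounded, and so is the $BV$ norm.

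Finally, the Sobolev inequality in $BV(\R^3)$, applied to $1_F|u_F|^2$, gives
$$\|u_F\|_{L^3(F)}^2\le C\big(\|u_F\|_{L^2(F)}\|\na u_F\|_{L^2(F)}+\|u_F\|^2_{L^2(\pa F)}\big),$$
and the $L^3$ bound follows from H\"older's and Young's inequalities.\qed

\subsection{Lifting of normal velocities}

Here $f=(f_0,\dots,f_N)$ is a family of smooth functions on the surfaces $\pa B_i$, with zero mean on each component.

\begin{proposition}{\bf (Uniform control of the hydrodynamic force)}\label{lifting}

\noindent
For $q\in\Kr$, there are linear maps $f\mapsto W_qf\in L^2(F(q))$ and $f\mapsto G_qf\in\R$ with the following properties.

\smallskip\noindent
i) The map $q\mapsto(1_{F(q)}W_qf,G_qf)$ is continuous from $\Kr$ to $L^2(\R^3)\times\R$. For $q\in K_+$, $G_qf$ is smooth in $q$, $W_qf$ is smooth in $(q,x)$ up to the boundary, and
$$\dv W_qf=0,\qquad(W_qf\cdot\nu_i)\circ q_i=f_i\quad(0\le i\le N).$$
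ii) Let $K'\subset\Kr$ be compact. Then $\|W_qf\|_{L^2}+|G_qf|\le C\|f\|_\ell$ on $K'$. Moreover, for $q\in K'\cap K_+$ and all smooth $u\in\cH_q$, with $\xi:=u_S$,
\begin{align}
\Big|\int_Fu_F\cdot(\pa_\xi+u_F\cdot\na)W_qf\Big|&\le C\|f\|_\ell\,\cN(u)^2,\label{inertia}\\
\big|a_q\big(u,(W_qf,0)\big)-\pa_\xi G_qf\big|&\le C\|f\|_\ell\,\cN(u).\label{viscous}
\end{align}
\end{proposition}

\noindent\emph{Proof.} By linearity, we may assume that only one component $f_i$ is nonzero. We call it $f$ and take $\|f\|_\ell\le1$. It is enough to work near a given $q^*\in\Kr$. Indeed, the local constructions can be glued by a smooth, locally finite partition of unity in $q$. By Lemma \ref{korn}, the derivatives of this partition contribute $O(\cN^2)$ to \eqref{inertia} and $O(\cN)$ to \eqref{viscous}, where $\cN:=\cN(u)$. We use the frame and the notation of Section \ref{film}, and take for $G_qf$ the number $G$ of Proposition \ref{propfilm}.

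\medskip
\noindent\emph{Step 1: construction.} Let $\cC:=\{y\in\omega,\ 0<z<h\}$. The volume element is $\jmath(y,z)\,dy\,dz$, with $\jmath=1+O(z)$. We set
$$\phi:=\chi_1\,(1-z/h)+(1-\chi_1)\chi_2.$$
Here $\chi_1$ is a fixed cutoff equal to $1$ near $\overline\cC$ and supported close to it, and $\chi_2$ is a fixed cutoff equal to $1$ on $\Gamma$ and supported in a thin collar. Thus $\phi=1$ on $\Gamma$, and $\phi=0$ on the boundaries of the other solids. In normal coordinates, we define $W_qf$ to be
$$w:=\jmath^{-1}\Big(-(\pa_z\phi)\,J+\dv_\Gamma(\phi J)\,\frac\pa{\pa z}\Big).$$
Let $q\in K_+$. The field $w$ is the curl of the product of $\phi$ and a smooth field. It is therefore solenoidal, and tangent to the boundaries on which $\phi$ vanishes. On $\Gamma$, $w\cdot\nu=\dv J=f$. In $\cC$,
\begin{equation}\label{wgap}
w=\jmath^{-1}\Big(v+(f-z\dv v)\frac\pa{\pa z}\Big).
\end{equation}
From \eqref{Fa} and $z\le h$, we deduce that in $\cC$
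\begin{equation}\label{wbounds}
w=v(y)+O(1),\qquad|\na w|\le C/h,\qquad\curl w=(\curl v)\na z+O(h^{-1/2}).
\end{equation}
For the last relation, note that the one-form dual to $w$ is the sum of three terms: the pullback of the one-form dual to $v$, a term $zM(y,z)v$ with $M$ smooth, and $\jmath^{-1}(f-z\dv v)\,dz$. The exterior derivatives of the last two are $O(1+|v|+z|\na v|+z|\na^2v|)$.

Outside $\cC\cap\{\vartheta=1\}$, the field $w$ and its first derivatives in $(q,x)$ are bounded. This region is harmless in all the estimates below. By Lemma \ref{integrals}, $w$ is bounded in $L^3(F)$ and in $L^1(\pa F)$. For $q\in K$, the formula for $w$ is continuous in $(q,x)$ at almost every $x$. With the $L^3$ bound, this proves i).

\medskip
\noindent\emph{Step 2: conservation of volume.} Let $\tilde u:=u_F-u_i$, and let $U:=\tilde u(\cdot,0)$, which is tangent to $\Gamma$. We introduce
$$E(y):=|U(y)|+\Big(\int_0^{h(y)}|\na\tilde u(y,z)|^2dz\Big)^{1/2}.$$
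By Lemma \ref{korn} and the Cauchy-Schwarz inequality,
\begin{equation}\label{E}
\|E\|_{L^2(\omega)}\le C\cN,\qquad|\tilde u-U|\le\sqrt h\,E\ \mbox{ in }\cC,\qquad\int_\cC\frac{|\tilde u|^2+|u_F|^2}h\le C\cN^2.
\end{equation}
The upper face $\{z=h\}$ moves with the normal velocity of $\tilde u$. So the divergence theorem gives, for any $p=p(y)\in C^1_c(\omega)$,
\begin{equation}\label{flux}
\int_\cC\tilde u\cdot\na p=\int_\omega\jmath(y,h)\,p\,\dot h.
\end{equation}
Take $p=\vartheta^2\dot h/h$. Then $h|\na p|\le C(|\xi|+|\vartheta\dot h|h^{-1/2})$, and the left-hand side is at most $C\int_\omega Eh|\na p|$. We infer that
\begin{equation}\label{hdot}
\|h^{-1/2}\dot h\|_{L^2(\omega)}\le C\cN.
\end{equation}
Now take $p=P$. Replacing $\tilde u$ by $U$, and the metric by its value at $z=0$, costs at most $C\int_\omega h^{3/2}E|\na P|\le C\cN$. Also $(\jmath-1)P$ is bounded. By \eqref{Fd},
\begin{equation}\label{pressure}
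\int_\omega hU\cdot\na P=\int_\omega P\dot h+O(\cN)=-\dot G+O(\cN).
\end{equation}

\medskip
\noindent\emph{Step 3: inertial terms.} In \eqref{inertia}, $\pa_\xi$ is taken at a fixed point of $\R^3$, whereas the dot refers to the frame of $S_i$. They are related by
$$(\pa_\xi+u_F\cdot\na)w=\dot w+\tilde u\cdot\na w+w\cdot\na u_i.$$
By \eqref{wgap}, $|\dot w|\le C(|\dot v|+h|\na\dot v|)$. Hence $\|\sqrt h\,\dot w\|_{L^2(\cC)}\le C\cN$, by \eqref{Fc} and \eqref{hdot}. Estimate \eqref{inertia} now follows from \eqref{wbounds} and the last bound in \eqref{E}.

\medskip
\noindent\emph{Step 4: dissipative terms.} We use $D(u_F)=D(\tilde u)$, the identity
$$2D(\tilde u):D(w)=\curl\tilde u\cdot\curl w+2\na\tilde u:(\na w)^T,$$
and \eqref{byparts}. The normal traces of $\tilde u$ and $w$ are respectively $O(|\xi|)$ and $O(1)$ in $C^1$, and $w$ is bounded in $L^1(\pa F)$. So all boundary terms that contain a normal trace or a rigid field are $O(\cN)$. We are left with
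\begin{equation}\label{split}
a_q(u,(w,0))=\mu\int_F\curl\tilde u\cdot\curl w+\sum_k\int_{\pa S_k}\tilde u\cdot(\alpha_k+2\mu\na\nu_k)w+O(\cN),
\end{equation}
where $\na\nu_k$ is extended by zero in the normal direction.

Let $r:=\vartheta\curl v=\OO(h^{-1})$. By \eqref{wbounds}, and since $\int_\cC h^{-1}\le C$, the first integral in \eqref{split} equals, up to $O(\cN)$,
$$\int_\cC\curl\tilde u\cdot r\na z=\int_\cC\tilde u\cdot(\na r\times\na z)+\int_{\{z=h\}}r\,\tilde u\cdot(\na z\times{\sf n}).$$
Here ${\sf n}=\nu-\na h+O(h)$ is the outer normal of $\cC$ on the upper face; the lower face does not contribute. As before, we replace $\tilde u$ by $U$ and the metric by its value at $z=0$. The error is at most
$$C\int_\omega\sqrt h\,E\,\big(h|\na r|+\sqrt h\,|r|\big)\le C\cN.$$
The result is $\int_\omega U\cdot(\na(hr)\times\nu)=-\int_\omega U\cdot\na^\perp(hr)$.

In the boundary integrals of \eqref{split}, we have $\tilde u=U+O(\sqrt hE)$ and $w=v+O(1)$ on both faces of $\cC$, and the two area elements differ by $O(h)$. Differentiating $\nu_j=\na(h-z)/|\na(h-z)|$, we find, as bilinear forms on $T_y\Gamma$,
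$$\na\nu_i(y)+\na\nu_j(y+h\nu)=\na^2h(y)+O(\sqrt h).$$
Since $|v|\le Ch^{-1/2}$, the boundary integrals equal $\int_\omega U\cdot(\alpha+2\mu\na^2h)v+O(\cN)$. Altogether,
$$a_q(u,(w,0))=\int_\omega U\cdot L_hv+O(\cN)=-\int_\omega hU\cdot\na P+O(\cN),$$
by \eqref{Fb}. With \eqref{pressure}, this proves \eqref{viscous}.\qed

\subsection{A Galerkin scheme with repulsion}

Let $d_j=d_j(q,x)$ be the signed distance to $S_j(q)$, positive outside. Let $K'\subset\Kr$ be compact. By (H2) and a partition of unity, there are $r_0>0$ and a smooth map $\zeta:{\cal G}\to\cR^N$ such that
\begin{equation}\label{separate}
(\zeta_i(q)-\zeta_j(q))(x)\cdot\na d_j(x)\ge1\quad\mbox{if }q\in K',\ i\ne j,\ x\in\pa S_i,\ d_j(x)\le r_0.
\end{equation}
A short motion along $\zeta$ separates all the solids. Hence $K_+$ is dense in $\Kr$. For large $n$, we may thus choose $q^{0,n}\to q^0$ in which all mutual distances exceed $1/n$.

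Let $\eta$ be smooth and nonincreasing on $(0,\infty)$, with $\eta(s)=s^{-2}$ near $0$ and $\eta=0$ on $[1,\infty)$. We introduce the repulsive potential
$$\Phi_n(q):=\sum_{i\ne j}\int_{\pa S_i(q)}\eta(nd_j).$$
For large $n$, it is smooth on $K_+$ and vanishes at $q^{0,n}$. It tends to $+\infty$ when a mutual distance $\delta$ tends to zero, because $\int_0^1(\delta+s)^{-2}s\,ds\to\infty$. Moreover,
\begin{equation}\label{repulsion}
-\pa_\xi\Phi_n=\sum_{i\ne j}\int_{\pa S_i}(\xi_i-\xi_j)\cdot\na d_j\ n|\eta'(nd_j)|.
\end{equation}

For $\varphi\in\cX$ and $q\in\Kr$, we set
$$\cL_q\varphi:=\big(\varphi_F+W_qf_q[\varphi],\ \varphi_S\big).$$
This belongs to $\cH_q$: for $q\in K_+$ by construction, and in general by continuity. Note that $\cL_q\varphi=\varphi$ when $f_q[\varphi]=0$.

Let $\cX^n$ be the finite-dimensional space of $\varphi\in\cX$ for which $\varphi_F$ is a polynomial of degree at most $n$. The union of these spaces is dense in $\cX$, as one sees by approximating a vector potential. Let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\Omega)\times\cR^N$. We look for $(q,b)(t)\in K_+\times\cX^n$ such that $\dot q=b_S$ and such that $u:=\cL_qb$ satisfies, for all $\varphi\in\cX^n$,
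\begin{multline}\label{galerkin}
\frac d{dt}\Big(\frac1n\langle b,\varphi\rangle+(u,\cL_q\varphi)_q\Big)-\rho_F\int_Fu_F\cdot(\pa_t+u_F\cdot\na)(\cL_q\varphi)_F\\
+a_q(u,\cL_q\varphi)+\pa_{\varphi_S}(\cV+\Phi_n)=0.
\end{multline}
Initially $q=q^{0,n}$, and $b$ is defined by $\frac1n\langle b,\varphi\rangle+(u,\cL_q\varphi)_q=(u^0,\cL_q\varphi)_q$ for all $\varphi\in\cX^n$. In the last product, $u^0$ is regarded as a field on $\R^3$.

The term in $1/n$ makes the mass matrix positive definite, even if $\cL_q$ has a kernel. So \eqref{galerkin} is an ordinary differential equation with smooth coefficients. It extends to time-dependent $\varphi$, provided one subtracts $\frac1n\langle b,\pa_t\varphi\rangle+\sum_i\rho_i\int_{S_i}u_i\cdot\pa_t\varphi_i$ from the left-hand side. We take $\varphi=b$, and use the transport theorem together with $u_i\cdot(u_i\cdot\na u_i)=0$. We obtain
\begin{equation}\label{energyn}
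\frac1{2n}\langle b,b\rangle+\frac12(u,u)_q+\cV(q)+\Phi_n(q)+\int_0^ta_q(u,u)\le\frac12(u^0,u^0)_{q^{0,n}}+\cV(q^{0,n}).
\end{equation}
Consequently $(q,b)$ stays in a compact subset of $K_+\times\cX^n$, and the solution is global. We denote it by $(q^n,b^n,u^n)$.

\section{Convergence}\label{convergence}

\subsection{A priori bounds. The repulsive forces}

Set $\cN_n:=a_{q^n}(u^n,u^n)^{1/2}$. As $\cV$ is bounded on $K$, \eqref{energyn} gives
\begin{equation}\label{bounds}
\sup_{t\ge0}\Big(\|u^n\|^2_{L^2}+\frac1n\langle b^n,b^n\rangle\Big)+\int_0^\infty\cN_n^2\le C.
\end{equation}
The paths $q^n$ are thus uniformly Lipschitz. Up to a subsequence, they converge locally uniformly to a Lipschitz path $q:[0,\infty)\to K$. We define
$$T:=\inf\{t\ge0,\ q(t)\notin\Kr\}\in(0,\infty].$$
Since $\Kr$ is relatively open, the alternative of Theorem \ref{thm1} holds. Fix $T'<T$. For large $n$, the paths $q^n|_{[0,T']}$ lie in a fixed compact set $K'\subset\Kr$. All further extractions are made diagonally as $T'\to T$.

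Let $\varphi$ be $C^1$ in time with values in $\cX^n$, and let $f^n:=f_{q^n}[\varphi]$. We introduce the modified momentum
$$p^n[\varphi]:=\frac1n\langle b^n,\varphi\rangle+(u^n,\cL_{q^n}\varphi)_{q^n}+G_{q^n}f^n.$$
Applying Proposition \ref{lifting} to the terms of \eqref{galerkin} that contain $W$, we find
\begin{multline}\label{master}
\frac d{dt}p^n[\varphi]-\frac1n\langle b^n,\pa_t\varphi\rangle-(u^n,\pa_t\varphi)_{q^n}-\rho_F\int_{F(q^n)}u_F^n\otimes u_F^n:\na\varphi_F\\
+a_{q^n}(u^n,\varphi)+\pa_{\varphi_S}\cV=-\pa_{\varphi_S}\Phi_n+{\cal E}^n,
\end{multline}
where
\begin{equation}\label{remainder}
|{\cal E}^n|\le C\|f^n\|_\ell\,(\cN_n+\cN_n^2)+C\Big\|\frac{df^n}{dt}\Big\|_\ell.
\end{equation}
The constant depends only on $K'$ and on the bound \eqref{bounds}.

Let $\lambda^n_{ij}$ be the nonnegative measure in $(t,x)$ with density $n|\eta'(nd_j)|$ with respect to $dt$ and the area measure of $\pa S_i(q^n(t))$. We take $\varphi=(0,\zeta(q^n(t)))$ in \eqref{master}. Then $p^n[\varphi]$ is bounded, and all the other terms except $\pa_{\varphi_S}\Phi_n$ are $O(1+\cN_n^2)$. By \eqref{separate} and \eqref{repulsion},
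\begin{equation}\label{impulse}
\sum_{i\ne j}\lambda^n_{ij}([s,t]\times\R^3)\le C(1+t-s),\qquad0\le s\le t\le T'.
\end{equation}
We may assume that $\lambda^n_{ij}$ converges vaguely to a measure $\lambda_{ij}\ge0$ on $[0,T)\times\R^3$. It is carried by the set of $(t,x)$ such that $(i,j,x)$ is a contact of $q(t)$.

\subsection{Strong convergence of the velocities}

\begin{lemma}\label{total}
Let $q\in\Kr$ and $v\in\cH_q$. If $(v,\cL_q\varphi)_q=0$ for all $\varphi\in\bigcup_n\cX^n$, then $v=0$.
\end{lemma}
\emph{Proof.} By density, the assumption holds for all $\varphi\in\cX$. In particular, $v$ is orthogonal to $\cL_q(0,v_S)$ and to the space ${\cal D}_\sigma(F)$ of solenoidal fields in $C_c^\infty(F)$. The difference $v-\cL_q(0,v_S)$ lies in $\cH^0:=\{w\in\cH_q,\ w_S=0\}$. It is thus enough to show that ${\cal D}_\sigma(F)$ is dense in $\cH^0$.

Let $w\in\cH^0$ be orthogonal to ${\cal D}_\sigma(F)$. By de Rham's theorem, $w=\na\pi$ in $F$. Let $\pi_M:=\max(-M,\min(\pi,M))$. As there are finitely many contact points, there are cutoffs $\chi_\eps$ with values in $[0,1]$, vanishing near these points, with $\chi_\eps\to1$ a.e. and $\|\na\chi_\eps\|_{L^2}\to0$. The boundary of $F$ is smooth on the support of $\chi_\eps$, so $\chi_\eps\pi_M$ extends to an element of $H^1(\R^3)$. Hence $\int_Fw\cdot\na(\chi_\eps\pi_M)=0$. Letting $\eps\to0$, and then $M\to\infty$, we get $w=0$.\qed

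\begin{proposition}\label{strong}
Up to a subsequence, $u^n(t)$ converges weakly in $L^2(\R^3)$ to some $u(t)\in\cH_{q(t)}$ for every $t<T$, and $u^n\to u$ strongly in $L^2((0,T')\times\R^3)$.
\end{proposition}
\emph{Proof.} Let $\varphi\in\bigcup_n\cX^n$ be independent of time. By \eqref{master}--\eqref{impulse}, $p^n[\varphi]$ is bounded in $BV(0,T')$. By Helly's theorem, applied to a countable basis, we may assume that $p^n[\varphi](t)$ converges for all such $\varphi$ and all $t$. By \eqref{bounds} and the continuity of $G$, so does $(u^n,\cL_{q^n}\varphi)_{q^n}(t)$.

Every weak cluster point of $(u^n(t))$ belongs to $\cH_{q(t)}$. Since $\cL_{q^n(t)}\varphi\to\cL_{q(t)}\varphi$ strongly in $L^2$, two cluster points have the same products with all the $\cL_{q(t)}\varphi$. By Lemma \ref{total}, they coincide. This proves the weak convergence.

By Rellich's theorem and dominated convergence, $u^n\to u$ in $L^2(0,T';H^{-1})$. For fields supported in $\overline\Omega$, the embedding of $BV\cap L^3$ in $L^2$ is compact. Ehrling's lemma and Lemma \ref{korn} then give, for all $\eps>0$,
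$$\|u^n-u^{n'}\|_{L^2}\le\eps(\cN_n+\cN_{n'})+C_\eps\|u^n-u^{n'}\|_{H^{-1}}.$$
With \eqref{bounds}, this shows that $(u^n)$ is a Cauchy sequence in $L^2((0,T')\times\R^3)$.\qed

\medskip
In particular $\dot q=u_S$, and $q^n\to q$ in $W^{1,1}(0,T')$.

\subsection{Energy inequality and momentum equation}

By Lemma \ref{korn}, the fields $1_{F(q^n)}\na u^n_F$ are bounded in $L^2((0,T)\times\R^3)$. The traces of $u_F^n$, pulled back by $q^n_i$, are bounded in $L^2((0,T)\times\pa B_i)$. Their weak limits can be identified locally. A point $(t,x)$ of the limit fluid domain has a neighbourhood which is fluid for large $n$. Likewise, near a point of $\pa S_i(q(t))$ which is not a contact point, a fixed one-sided neighbourhood in the frame of $S_i$ is fluid for large $n$ and nearby times, and there $u^n_F$ converges weakly in $L^2H^1$. At each time $t<T$, the contact points have zero area. So the weak limits are $1_{F(q)}\na u_F$ and the traces of $u_F$. Inequality \eqref{energy} now follows from \eqref{energyn} by lower semicontinuity.

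\medskip
Let $\varphi$ be $C^1$ on $[0,T']$, with values in a fixed $\cX^{n_0}$ and $\varphi(T')=0$. We integrate \eqref{master} in time. Since $f^n(T')=0$, we have $\sup_t\|f^n\|_\ell\le\int_0^{T'}\|df^n/dt\|_\ell$. This integral therefore controls $\int{\cal E}^n$, and also the terms in $W$ and $G$ of $p^n[\varphi](0)$. It converges as $n\to\infty$, because $q^n\to q$ in $W^{1,1}$. The terms in $b^n$ are $O(n^{-1/2})$. The convective term converges by Proposition \ref{strong}, and the linear terms by the weak convergences above. We obtain
\begin{equation}\label{limit}
\Big|\cM(\varphi)-\sum_{i\ne j}\int(\varphi_i-\varphi_j)\cdot\nu_j\,d\lambda_{ij}\Big|\le C\int_0^{T'}\Big\|\frac d{dt}f_q[\varphi]\Big\|_\ell\,dt.
\end{equation}
Both sides are continuous for the norm of $W^{1,1}(0,T';C^{\ell+1}(\overline\Omega)\times\cR^N)$. By density, \eqref{limit} holds for all $\varphi\in\cX_T$ supported in $[0,T']$. At a contact,
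$$(\varphi_i-\varphi_j)\cdot\nu_j=-(\varphi_i-\varphi_F)\cdot\nu_i-(\varphi_j-\varphi_F)\cdot\nu_j,$$
so the sum in \eqref{limit} is bounded by $C\sup_t\|f_q[\varphi]\|_\ell$. This yields \eqref{stress}. In particular $\cM(\varphi)=0$ when $f_q[\varphi]\equiv0$, and Theorem \ref{thm1} is proved.

\subsection{Large time behaviour}

We prove Theorem \ref{thm2} ii). If $\Kr=K$, then $T=\infty$ and we can take $K'=K$. The constants in \eqref{remainder} and \eqref{impulse} no longer depend on $T'$. We may assume that $\cN_n^2dt$ converges vaguely to a finite measure ${\mathfrak m}$ on $[0,\infty)$. Then $\eps(s):={\mathfrak m}([s,s+1])$ tends to zero as $s\to\infty$. By Lemma \ref{korn}, the oscillation of $q$ on $[s,s+1]$ is at most $C\sqrt{\eps(s)}$.

We take $\varphi=(0,\xi)$ in \eqref{master}, with $\xi$ constant. Setting $\Lambda(q):=G_qf_q[\varphi]$, we get
$$\frac d{dt}p^n[\varphi]+\pa_\xi\cV=-\pa_\xi\Phi_n+O(\cN_n+\cN_n^2),\qquad p^n[\varphi]=\Lambda(q^n)+O(\cN_n+n^{-1/2}).$$
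Let $\theta\in C_c^\infty(0,1)$ be nonnegative, with integral $1$, and let $\theta_s:=\theta(\cdot-s)$. We multiply by $\theta_s$, integrate, and let $n\to\infty$:
$$\Big|\int\theta_s\,\pa_\xi\cV(q)\,dt-\sum_{i\ne j}\int\theta_s\,(\xi_i-\xi_j)\cdot\nu_j\,d\lambda_{ij}\Big|\le\Big|\int\theta_s'\,\Lambda(q)\,dt\Big|+C\big(\sqrt{\eps(s)}+\eps(s)\big).$$
The right-hand side tends to zero as $s\to\infty$, because $\Lambda$ is uniformly continuous on $K$ and $\int\theta'=0$.

Suppose now that $s_k\to\infty$ and $q(s_k)\to q^\infty$. By \eqref{impulse}, the projections on $\R^3$ of the measures $\theta_{s_k}\lambda_{ij}$ are bounded. Along a subsequence, they converge to nonnegative measures carried by the finite sets $\pa S_i(q^\infty)\cap\pa S_j(q^\infty)$. This gives \eqref{equilibrium}.

\section{Regular and singular configurations}\label{geometry}

\subsection{Generic shapes}

We prove Theorem \ref{thm2} i).

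\medskip
\noindent\emph{Step 1: openness.} Consider a sequence of shapes converging to shapes for which $\Kr=K$, and a non-overlapping configuration for each of them. A subsequence of these configurations converges to some $q^*\in K$. Near the contacts of $q^*$ the gap functions converge in $C^\infty$, and there are no contacts elsewhere. So \eqref{normalform}--\eqref{finitetype} and the strict inequalities in (H2) persist, and the configurations are eventually regular. This proves openness. The same argument shows that the property ``(H1) holds on $K$'' is open.

\medskip
\noindent\emph{Step 2: density of (H1).} We replace each $\pa B_i$ by the normal graph of $\beta_i$, a small element of the space ${\cal P}$ of polynomials of degree at most $7$ on $\R^3$. Fix $i\ne j$ and $\beta_j$. Let the perturbed solid $j$ be placed by a relative rigid motion $R\in SE(3)$. Near a point of tangency with the perturbed solid $i$, its boundary is a graph $z=b(R,y)$ over the original $\pa B_i$. The function $h:=b(R,\cdot)-\beta_i$ is comparable to the distance between the two surfaces. In a chart, consider the following sets of $7$-jets of $h$.
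\begin{itemize}
\item The jets whose derivatives of order at most $3$ vanish. This set has codimension $10$.
\item The jets with $\pa_1h=0$, $\pa_1^2h\ne0$, such that the critical value $\gamma(y_2)$ of $h(\cdot,y_2)$ has vanishing derivatives of orders $0,\dots,7$. Adding a function of $y_2$ to $h$ adds the same function to $\gamma$. So these conditions are independent, and define a submanifold of codimension $9$.
\item The same set, with the two variables exchanged.
\end{itemize}
Polynomials realize all $7$-jets, so $(\beta_i,R,y)\mapsto j^7_yh$ is a submersion. The parameters $(R,y)$ have dimension $8$. The preimages of the three sets are therefore countable unions of manifolds of dimension less than $\dim{\cal P}$, and their projections to ${\cal P}$ are negligible. By Fubini's theorem, for almost every small $(\beta_0,\dots,\beta_N)$, no contact has a jet in these sets.

For such shapes, consider any contact. If $\na^2h$ vanished there, so would the third derivatives, as $h\ge0$; this is excluded. Hence $h$ has the form \eqref{normalform}, with $\gamma$ vanishing to order at most $7$. This is (H1).

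\medskip
\noindent\emph{Step 3: density of (H2).} We start from shapes satisfying (H1) on $K$, and replace every solid $B_i$, including $B_0$, by $\{d_i<-s\}$. For small $|s|$, (H1) still holds by Step 1. Suppose that (H2) fails at a configuration $q$ of the new shapes, with contacts $(i_l,j_l,x_l)$, $1\le l\le L$. By Gordan's alternative, there are $\lambda_l\ge0$ with $\sum\lambda_l=1$ and
\begin{equation}\label{selfstress}
\sum_l\lambda_l\,(\xi_{i_l}-\xi_{j_l})(x_l)\cdot\nu_{j_l}(x_l)=0\qquad\mbox{for all }\xi\in\cR^N.
\end{equation}
With the signed distances of the \emph{original} shapes, define
$${\cal A}(q,x,\lambda):=\sum_{l=1}^L\lambda_l\big(d_{i_l}(q,x_l)+d_{j_l}(q,x_l)\big).$$
This function does not depend on $s$. It is smooth on the open subset of ${\cal G}\times\R^{3L}\times\{\sum\lambda_l=1\}$ where each $x_l$ lies in fixed tubular neighbourhoods of the two corresponding boundaries. The point above is critical. Indeed, it is critical in $x_l$ because the normals are opposite, in $\lambda$ because all the brackets equal $-2s$, and in $q$ by \eqref{selfstress}. So $-2s$ is a critical value of one of countably many smooth functions. By Sard's theorem, (H2) holds on $K$ for almost every small $s$. This ends the proof.

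\medskip
The interpretation of jammed configurations as critical points is known for hard spheres \cite{BBK}. For balls in a larger sphere, (H1) is automatic, and Step 3 only changes the radii. By Fubini's theorem, $\Kr=K$ for almost all radii, as announced.

\subsection{Test functions at contact}

We call a contact nondegenerate if the Hessian of the gap is positive definite.

\begin{lemma}\label{rich}
Assume that all contacts of $q\in K$ are nondegenerate. Let $\xi\in\cR^N$ satisfy $(\xi_i-\xi_j)(x)\cdot\nu_j(x)=0$ at each contact $(i,j,x)$. Then there is $\varphi\in\cX$ with $\varphi_S=\xi$ and $f_q[\varphi]=0$.
\end{lemma}
\emph{Proof.} Near a contact, choose Cartesian coordinates $(y,z)$ in which $S_i=\{z<b_-(y)\}$ and $S_j=\{z>b_+(y)\}$. Let $h:=b_+-b_-$. For any smooth planar field $v(y)$, the field
$$\xi_j+\big(v,\ \dv_y((b_+-z)v)\big)$$
is smooth and solenoidal, with the required normal trace on $\pa S_j$. It has the required normal trace on $\pa S_i$ if
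$$\dv(hv)=f,\qquad f:=(\xi_i-\xi_j)(y,b_-(y))\cdot(-\na b_-,1).$$
By assumption, $f$ vanishes at the contact point. We pass to Morse coordinates and absorb the Jacobian in $v$ and $f$, so that $h=|y|^2$. Writing $f=y\cdot Y(y)$ with $Y$ smooth, we have the smooth solution
$$v(y)=\frac12Y(y)-\frac y2\int_0^1s^3(\dv Y)(sy)\,ds.$$

It remains to glue. Let ${\bf a}$ be a vector potential of this local field, and let ${\bf a}_k$ be a vector potential of $\xi_k$. For $k=i,j$, the tangential part of ${\bf a}-{\bf a}_k$ on $\pa S_k$ is curl free near the contact point. After adding to ${\bf a}_k$ a gradient supported near that point, we may assume that this tangential part vanishes there. We do so at every contact. A partition of unity then gives a smooth field on $\R^3$ with the same tangential trace as ${\bf a}_k$ on each $\pa S_k$. We take its curl as $\varphi_F$.\qed

\subsection{A wedge without weak solution}

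We prove Theorem \ref{thm3}. The idea is that a body may be blocked although it is free to move at first order, a phenomenon familiar in the theory of grasping \cite{RB}.

Let $S_1(q^0)$ be the unit ball. Choose a smooth bounded container which contains its closure except for the two points $\pm e_1$, and which is given near these points by
$$|x_1|<1+x_3^3-x_2^4.$$
At both contacts the Hessian of the gap is the identity, so (H1) holds. If the ball is raised by a small $s>0$, the gap near $\pm e_1$ is at least $s^3-3s^2|y|+|y|^2/4>0$, where $y=(x_2,x_3-s)$. Hence $q^0\in\overline{K_+}$.

Suppose that $(q,u)$ is a weak solution on $[0,T)$ with $u^0=0$, and let $c(t)$ be the center of the ball. Since $c\pm e_1\in\overline\Omega$, we have
$$|c_1|+c_2^4\le c_3^3$$
as long as $c$ is small. On the other hand, \eqref{energy} implies $\cV(q(t))\le\cV(q^0)$, that is $c_3\le0$. By continuity, $c\equiv0$. Then \eqref{energy} forces $u\equiv0$.

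The translation $e_3$ is tangent to the wall at both contacts. Let $\varphi$ be the corresponding field from Lemma \ref{rich}, and let $\theta\in C_c^\infty(0,T)$ have integral $1$. Then $\theta\varphi$ is an admissible test function, and
$$\cM(\theta\varphi)=\frac{4\pi}3(\rho_1-\rho_F)\ne0.$$
This contradiction proves the theorem.

\appendix

\section{The lubrication problem for a quadratic gap}

We prove Lemma \ref{model}. Let $\Sigma:=\{1<Q<4\}$, whose area is $6\pi\sigma^{-1/2}$. For a function homogeneous of degree $-2$, the integral over $\Sigma$ is $\ln2$ times the integral over the unit circle. The divergence of a field homogeneous of degree $-1$ has zero integral over $\Sigma$. So the integrations by parts below produce no boundary terms.

\medskip
\noindent\emph{Step 1: existence.} Let $R$ be a smooth field, homogeneous of degree $-1$. We solve
\begin{equation}\label{general}
L_Qv+Q\na\Pi=R,\qquad v=Q^{-1}\na^\perp\Psi,
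\end{equation}
with $\Psi$ homogeneous of degree $2$ and $\Pi$ homogeneous of degree $-2$. We identify $\Psi$ with its restriction to the unit circle ${\mathbb S}^1$, and consider the variational problem
\begin{equation}\label{variational}
\int_\Sigma\mu Q\curl v\,\curl v'+v\cdot(\alpha+2\mu A)v'=\int_\Sigma R\cdot v'\qquad\mbox{for all }v'=Q^{-1}\na^\perp\Psi',
\end{equation}
where $\Psi'$ is homogeneous of degree $2$. For each $A$, the left-hand side is coercive on $H^2({\mathbb S}^1)$. Indeed, $v$ controls $\na\Psi$ and $\Psi=\frac12X\cdot\na\Psi$, and $\curl v$ then controls $\Delta\Psi$. By the Lax-Milgram theorem there is a unique solution. It satisfies
\begin{equation}\label{scalar}
\curl\big(Q^{-1}L_Q(Q^{-1}\na^\perp\Psi)\big)=\curl(R/Q).
\end{equation}
This is an elliptic equation with principal part $-\mu Q^{-1}\Delta^2$. Hence $\Psi$ is smooth, and it depends smoothly on $A$ if $R$ does. The field $Y:=(R-L_Qv)/Q$ is curl free and homogeneous of degree $-3$. It is thus the gradient of $\Pi:=-\frac12X\cdot Y$, and \eqref{general} holds. Conversely, every homogeneous solution of \eqref{general} satisfies \eqref{variational}.

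\medskip
\noindent\emph{Step 2: uniform estimates on the gradients.} Suppose that $R=\eps\,\OO(Q^{-1/2})$ for some $\eps>0$. Taking $v'=v$ in \eqref{variational}, we get
$$\|\na\Psi\|_{L^2(\Sigma)}\le C\|R\|_{L^2(\Sigma)}\le C\eps\sigma^{-1/4}.$$
As $|\na\sqrt Q|\le C$, the discs of a fixed small radius centered on $\{Q=2\}$ lie in $\Sigma$. On them, \eqref{scalar} is uniformly elliptic, with uniformly smooth coefficients and no term of order zero. We apply interior estimates to $\Psi$ minus its mean value on such a disc. By homogeneity and \eqref{general}, this gives
\begin{equation}\label{gradients}
\na\Psi=\eps\sigma^{-1/4}\,\OO(Q^{1/2}),\qquad\na\Pi=\eps\sigma^{-1/4}\,\OO(Q^{-3/2}).
\end{equation}

\medskip
\noindent\emph{Step 3: the functions $\Psi_A$ and $\Pi_A$.} They correspond to $R=\sigma X/Q$, for which $\eps=\sigma^{1/2}$. So \eqref{gradients} bounds their derivatives as required. To bound the functions themselves, diagonalize $A$, with $X_1$ along the larger eigenvalue. Then $|X_1|\le C\sqrt Q$. The problem is invariant under the reflection $X_1\mapsto-X_1$. By uniqueness, $v$ commutes with this reflection, which means that $\Psi_A$ is odd in $X_1$. Integrating $\pa_1\Psi_A$ from $X_1=0$, we obtain $|\Psi_A|\le C\sigma^{1/4}Q$. Integrating $\pa_1\Pi_A$ from infinity, we obtain
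$$|\Pi_A(X)|\le C\sigma^{1/4}\int_0^\infty(Q(X)+s^2)^{-3/2}ds\le C\sigma^{1/4}Q(X)^{-1}.$$

\medskip
\noindent\emph{Step 4: derivatives in $A$.} We differentiate \eqref{modeleq} with respect to $A$. Since $\pa_AQ=\sigma^{-1}\OO(Q)$, the pair $(\pa_A\Psi_A,\pa_A\Pi_A)$ solves \eqref{general} with a source $\sigma^{-1}\OO(Q^{-1/2})$. Hence \eqref{gradients} holds for this pair with the factor $\sigma^{-5/4}$. Euler's relation and $|X|\le C(Q/\sigma)^{1/2}$ then bound the two functions themselves, with the factor $\sigma^{-7/4}\le C\sigma^{-2}$. The lemma follows.\qed

\end{document}
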